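\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbL}{\mathbb L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Lot}{\otimes^{L}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}[equation]{Example}

\begin{document}

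\title[$K$-regularity of non-noetherian rings]
{$K$-regularity, divided powers,\\ and Vorst's conjecture for non-noetherian rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a stably coherent commutative ring of valuative dimension $d$ is regular if and only if it is $K_{2d+3}$-regular. With no finiteness hypothesis at all, we prove that the local rings of a $K$-regular ring are regular in the sense of Andr\'e. Both results hold in every characteristic.
\end{abstract}

\maketitle

\section*{Introduction}

By a theorem of Quillen, adjoining polynomial variables to a regular noetherian ring does not change its $K$-theory. Gersten \cite{Ge} saw that the noetherian hypothesis is not the point. Call a coherent ring \emph{regular} if it has finite weak dimension, and call a ring \emph{stably coherent} if its polynomial rings are coherent. Then Quillen's theorem holds for all regular stably coherent rings, such as valuation rings; see also \cite{AMM,KM}. In this paper we prove a converse.

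A ring $R$ is \emph{$K_n$-regular} if $K_n(R)\to K_n(R[t_1,\dots,t_m])$ is bijective for every $m$, and \emph{$K$-regular} if this holds for all $n$. Vorst \cite{Vo} conjectured that a $K_{d+1}$-regular algebra of dimension $d$, essentially of finite type over a field, is regular. Corti\~nas, Haesemeyer and Weibel \cite{CHW} proved this in characteristic zero. Geisser and Hesselholt \cite{GH} treated perfect fields of characteristic $p$ assuming resolution of singularities. Kerz, Strunk and Tamme \cite{KST} removed that assumption and allowed many excellent rings. In characteristic zero, $K_2$-regularity is now known to imply normality \cite{HW}, and to imply smoothness for local complete intersections \cite{Sh}, toric varieties \cite{HH} and finite quotient singularities \cite{SS}.

Vorst already wondered whether finiteness hypotheses are needed; see \cite[\S4]{MM}. The closest earlier work we know on this point is that of Mondal and Mukhopadhyay \cite{MM}, on algebras with vanishing differentials in characteristic zero.

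To state our result we need a notion of regularity for arbitrary local rings $(A,\fm,k)$. Put
\[
\delta(A)=\ker\bigl(\Sym^2_A(\fm)\to\fm^2\bigr).
\]
This is the Andr\'e--Quillen homology group $H_2(A,k,k)$, and for noetherian $A$ it vanishes exactly when $A$ is regular \cite{An}. We say that $A$ is \emph{regular in the sense of Andr\'e} if $\delta(A)=0$.

We also need the \emph{valuative dimension} of a ring $R$. It is the supremum, over all primes $\fp$, of the ranks of the valuation rings of $\kappa(\fp)$ containing $R/\fp$. For noetherian rings it is the Krull dimension, and it is the dimension for which Weibel's vanishing conjecture survives beyond them; see \cite{Ke}.

\begin{thm}\label{thm:main-intro}
Let $R$ be a commutative ring, and let $(A,\fm,k)$ be its local ring at a prime ideal.
\newline
(a) If $R$ is $K$-regular, then $A$ is regular in the sense of Andr\'e, and $\gr_\fm A$ is the polynomial ring $\Sym_k(\fm/\fm^2)$.
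\newline
(b) If $R$ has valuative dimension at most $d$ and is $K_{2d+3}$-regular, the conclusions of (a) hold. Moreover $\dim_k\fm/\fm^2\le d$, we have $\Tor^A_*(k,k)=\Lambda^*(\fm/\fm^2)$, and $k$ has flat dimension at most $2d$ over $A$.
\newline
(c) (Vorst's conjecture for coherent rings) If $R$ is as in (b) and is coherent, then $R$ is regular, of weak dimension at most $2d$.
\end{thm}

Together with Gersten's theorem, (c) shows that for a stably coherent ring of valuative dimension $d$, regularity, $K$-regularity and $K_{2d+3}$-regularity are equivalent. It applies, for instance, to finitely presented algebras over valuation rings of finite rank. Part (a) implies that a $K$-regular algebra of finite presentation over a perfect ring, or over an absolutely integrally closed ring, is smooth (Corollary \ref{cor:smooth}). Coherence cannot be dropped if one wants the usual consequences of regularity: in Section \ref{sec:example} we give a $K$-regular local ring of valuative dimension one which is not a domain.

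We do not obtain Vorst's bound $d+1$. Where \cite{CHW} applies, it is therefore sharper than (c). Nor do we settle whether $K_2$-regularity always implies regularity.

The main step is a bound which does not involve the dimension at all. Let $x_1,\dots,x_r\in\fm$, and let $f$ be a form of degree $s\ge2$ over $A$ with $f(x_1,\dots,x_r)=0$. We call $f$ a \emph{relation of degree $s$ among $r$ elements}. It has a class in $\delta(A)$, obtained by sending a product $a_1\cdots a_s$ to $a_1\cdot(a_2\cdots a_s)\in\Sym^2_A(\fm)$.

\begin{thm}\label{thm:relation-intro}
Let $A$ be a $K_n$-regular local ring. If $s\ge2$ and $n\ge2\lfloor r/s\rfloor+3$, then every relation of degree $s$ among $r$ elements has class zero in $\delta(A)$.
\end{thm}

This says something even for varieties. For example, a singularity with a binomial among its minimal equations is never $K_7$-regular, whatever its dimension and characteristic.

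In Section \ref{sec:cdh} we show that $K_n$-regularity forces Hochschild homology to satisfy $cdh$-descent in a range of degrees. The strategy is that of \cite{CHW}, with the trace methods available today. In Section \ref{sec:cone} we deduce that classes of large weight in the Hochschild homology of a cone die in every $K_n$-regular ring. This is modelled on the Koszul complex proof of the Brian\c con--Skoda theorem, in the derived form of \cite{MMRS}. In Section \ref{sec:criterion} we apply it to the divided powers of a relation, proving Theorem \ref{thm:relation-intro} and part (a). The use of divided powers in Hochschild homology to detect singularities goes back to \cite{AV,AI}. Parts (b) and (c) are proved in Section \ref{sec:main}, and Section \ref{sec:example} contains the example.

\medskip
{\bf Notation}

All rings are commutative. An \emph{animated ring} is a simplicial commutative ring up to weak equivalence. We write $HH(R)=R\otimes S^1$ for derived Hochschild homology over $\Z$, an animated $R$-algebra, and $\bbL_R$ for the cotangent complex over $\Z$. Tensor products involving complexes or animated rings are derived. Complexes are indexed homologically, and a spectrum is \emph{$n$-connected} if $\pi_i=0$ for $i\le n$. The degree in a graded ring is called the \emph{weight}. For $y=(y_1,\dots,y_r)$ in $R$, we regard the Koszul complex $\Kos(y;R)=R\Lot_{\Z[Y_1,\dots,Y_r]}\Z$ as an animated ring.

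The homotopy groups of an animated ring carry natural divided powers $\gamma_m:\pi_{2j}\to\pi_{2jm}$ for $j\ge1$, satisfying the usual formula for $\gamma_m(u+v)$; see \cite{Ri}. In a graded animated ring, $\gamma_m$ multiplies weights by $m$.

We use freely that $K_n$-regularity implies $K_{n-1}$-regularity and passes to localizations \cite[2.1, 1.9]{Vo}, to \'etale algebras \cite[3.2]{vdK}, and to filtered colimits.

For a presheaf of spectra $E$ on separated schemes of finite type over $\Z$, let $\bbH(-,E)$ be its $cdh$ sheafification and let $\cF_E$ be the fiber of $E\to\bbH(-,E)$. For an arbitrary ring $A$, we define $\bbH(A,E)$ and $\cF_E(A)$ as the colimits of their values on the finitely generated subrings of $A$.

\section{$cdh$-descent}\label{sec:cdh}

In this section we extend one direction of \cite[Corollary 1.7]{CHW} to all rings. The idea is to tensor with an auxiliary animated ring after choosing the $cdh$ covers.

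We need two standard facts about the $cdh$ topology; see \cite{Voe,GK,EHIK}. First, a presheaf of spectra is a sheaf if and only if it vanishes on the empty scheme and has the Mayer--Vietoris property for Nisnevich and abstract blow-up squares. Hence colimits of sheaves are sheaves, and $E\mapsto\cF_E(A)$ preserves colimits. Second, a map of presheaves becomes an equivalence after sheafification if it is an equivalence on the stalks at henselian valuation rings. In particular, $\cF_E(A)$ depends only on the values of $E$ on affine schemes.

For an animated ring $B$, write $E^B$ for the presheaf $X\mapsto E(X\otimes_\Z B)$. Fix a ring $A$ and put
\[
\Phi(B)=\cF_{K^B}(A).
\]

\begin{lem}\label{lem:sifted}
The functor $\Phi$ commutes with sifted colimits of animated rings.
\end{lem}

\begin{proof}
It suffices to prove this modulo each prime $p$ and rationally. Land and Tamme \cite[Theorem A.2]{LT} showed that a localizing invariant satisfies $cdh$-descent if it is truncating, that is, if its value on a connective ring depends only on $\pi_0$. If $E$ is truncating, so is $E^B$.

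The fiber of $K\to TC$ is truncating by \cite{DGM}. Hence $\Phi(B)/p\simeq\cF_{TC^B/p}(A)$, and $TC/p$ commutes with sifted colimits of animated rings by \cite[Corollary 2.15]{CMM}.

Now let $HC$, $HN$ and $HP$ denote the cyclic, negative cyclic and periodic cyclic homology of $-\otimes\Q$. By Goodwillie's theorems, $HP$ and the fiber of $K\otimes\Q\to HN$ are truncating; see \cite[\S3]{LT}. The fiber sequence $\Sigma HC\to HN\to HP$ then gives $\Phi(B)\otimes\Q\simeq\Sigma\cF_{HC^B}(A)$, and $HC$ commutes with sifted colimits.
\end{proof}

\begin{lem}\label{lem:poly}
If $A$ is $K_n$-regular and $B$ is a polynomial ring over $\Z$, then $\Phi(B)$ is $n$-connected.
\end{lem}

\begin{proof}
We may assume that $B$ has finitely many variables. The presheaf $KH^B$ is a $cdh$ sheaf \cite{Ci}. The map $K^B\to KH^B$ is an equivalence on valuation rings, because they are $K$-regular \cite{KM}. So $\Phi(B)$ is the fiber of $K(A\otimes B)\to KH(A\otimes B)$. Since $A\otimes B$ is $K_n$-regular, this fiber is $n$-connected by \cite{We}.
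\end{proof}

\begin{thm}\label{thm:descent}
If $A$ is $K_n$-regular, then $\cF_{HH}(A)$ is $(n-1)$-connected.
\end{thm}

\begin{proof}
For $N\ge1$, let $\Phi_N$ be the cofiber of $\Phi(\Z)\to\Phi(\Z\oplus\Z[N])$, where $\Z\oplus\Z[N]$ is the trivial square-zero extension. This ring has a simplicial resolution $B_\bullet$ by polynomial rings with $B_q=\Z$ for $q<N$. By Lemma \ref{lem:sifted}, $\Phi_N$ is the realization of the cofibers of the split maps $\Phi(\Z)\to\Phi(B_q)$. These are $n$-connected by Lemma \ref{lem:poly}, and zero for $q<N$. Thus $\Phi_N$ is $(n+N)$-connected.

The theorem of Dundas and McCarthy \cite{DM} is a natural equivalence
\[
THH(R)\simeq\colim_N\Sigma^{-N-1}\bigl(K(R\oplus R[N])/K(R)\bigr).
\]
Therefore $\cF_{THH}(A)\simeq\colim_N\Sigma^{-N-1}\Phi_N$ is $(n-1)$-connected. Finally, $HH=THH\otimes_{THH(\Z)}\Z$, so $\cF_{HH}(A)\simeq\cF_{THH}(A)\otimes_{THH(\Z)}\Z$ is $(n-1)$-connected as well.
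\end{proof}

\section{Hochschild homology of a cone}\label{sec:cone}

In this section we prove a vanishing result, and construct the maps to which it will be applied. All later uses of $K$-regularity go through Proposition \ref{prop:cone}.

If $R$ is a non-negatively graded ring and $M$ is a complex of graded $R$-modules, we write $M_{>r}$ for the subcomplex of weights greater than $r$.

\begin{prop}\label{prop:cone}
Let $R=\bigoplus_{w\ge0}R_w$ be a graded ring of finite type over $\Z$, generated by $R_1$ over $R_0$. Let $y_1,\dots,y_r\in R_1$ be such that the open sets $D_+(y_i)$ cover $\Proj R$, and put $\Kos=\Kos(y;R)$.

Let $R\to A$ be a homomorphism to a $K_n$-regular ring, and let $\rho:HH(A)\to N$ be an $A$-linear map to a complex with $\pi_jN=0$ for $j\ge n$. Then the $R$-linear composite
\[
\bigl(HH(R)\otimes_R\Kos\bigr)_{>r}\longrightarrow HH(A)\otimes_R\Kos\xrightarrow{\ \rho\ }N\otimes_R\Kos
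\]
is null.
\end{prop}

\begin{proof}
By Theorem \ref{thm:descent}, every $A$-linear map $\cF_{HH}(A)\to N$ is null. So $\rho$ factors through $\bbH(A,HH)$.

Let $Z=\Proj R$, and let $Y$ be the relative spectrum of $\bigoplus_{w\ge0}\cO_Z(w)$. The map $Y\to\Spec R$ is proper and is an isomorphism away from $\Spec R_0$, whose preimage is the zero section $Z$. Put
\[
H=HH(Y)\times_{HH(Z)}HH(R_0).
\]
Computing $HH(Y)$ and $HH(Z)$ with the cover by the $D_+(y_i)$ makes $H$ a complex of graded $R$-modules, and $HH(R)\to H$ preserves weights. By the Mayer--Vietoris property, $HH(R)\to\bbH(R,HH)$ factors through $H$. Hence so does $HH(R)\to N$, and it is enough to show that $H\otimes_R\Kos$ vanishes in weights greater than $r$.

The complex $\Kos$ is built from copies of $R$ generated in weights at most $r$. Since $HH(Z)$ and $HH(R_0)$ lie in weight $0$, their tensor products with $\Kos$ lie in weights at most $r$.

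Each nonempty intersection of the charts of $Y$ has the form $\Spec C[y_i]$ for some $i$, where $C$ has weight $0$ and $y_i$ is a polynomial variable. We have $HH(C[y_i])=HH(C)\otimes_\Z HH(\Z[y_i])$. The cone of multiplication by $y_i$ on $HH(\Z[y_i])$ is $\Z\oplus\Z\,dy_i[1]$, which lies in weights $0$ and $1$. The other $r-1$ Koszul factors raise the weight by at most $r-1$. Thus $HH(Y)\otimes_R\Kos$ also lies in weights at most $r$.
\end{proof}

For a polynomial ring $R$, the $1$-truncation of $HH(R)$ is the trivial square-zero extension $R\oplus\Omega^1_R[1]$. Left Kan extension gives a natural map of animated $R$-algebras
\begin{equation}\label{eq:h}
h:HH(R)\longrightarrow R\oplus\bbL_R[1]
\end{equation}
for every ring $R$. Its fiber is $1$-connected, and it preserves weights when $R$ is graded.

Now let $(A,\fm,k)$ be local, and let $i\in\{1,2\}$. An $A$-linear map $\lambda:\bbL_A\to k[i-1]$, composed with $h$, gives a map of animated rings $HH(A)\to k\oplus k[i]$. Given $m$ such maps $\lambda_1,\dots,\lambda_m$, the pinch map $S^1\to S^1\vee\dots\vee S^1$ yields a map of animated $A$-algebras
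\begin{equation}\label{eq:rho}
\rho:HH(A)\longrightarrow HH(A)^{\otimes_A m}\longrightarrow N=(k\oplus k[i])^{\otimes_k m}.
\end{equation}
The homotopy of $N$ lies in degrees at most $im$. The projection of $\rho$ to the $a$th factor is the map defined by $\lambda_a$. We also write $\rho$ for the induced map $HH(A)\otimes_Ak\to N$.

\begin{lem}\label{lem:detect}
(a) If $dx_1,\dots,dx_m$ are linearly independent in $\Omega^1_A\otimes_Ak$, there is a map \eqref{eq:rho} with $i=1$ such that $\rho(dx_1\cdots dx_m)\ne0$.
\newline
(b) If $u\in\pi_2(HH(A)\otimes_Ak)$ has nonzero image in $\pi_1(\bbL_A\otimes_Ak)$, then for every $m\ge1$ there is a map \eqref{eq:rho} with $i=2$ such that $\rho(\gamma_m(u))\ne0$.
\end{lem}

\begin{proof}
Let $v_a\in\pi_iN$ be the generator coming from the $a$th factor. The $v_a$ form a basis of $\pi_iN$, and $v_1\cdots v_m\ne0$.

For (a), choose the $\lambda_a$ dual to the $dx_a$, so that $\rho(dx_a)=v_a$.

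For (b), take all the $\lambda_a$ equal to one functional with value $1$ on the image of $u$. Then $\rho(u)=v_1+\dots+v_m$. For $j\ge2$ we have $\gamma_j(v_a)=0$, because $\pi_{2j}(k\oplus k[2])=0$. The sum formula gives $\rho(\gamma_m(u))=v_1\cdots v_m$.
\end{proof}

\section{A criterion for regularity}\label{sec:criterion}

In this section we prove Theorem \ref{thm:relation-intro} and part (a) of Theorem \ref{thm:main-intro}. We first describe $\delta(A)$ in terms of a presentation.

Call a local ring \emph{ind-regular} if it is a filtered colimit of regular noetherian local rings along local maps. Every local ring is a quotient of an ind-regular one, namely of a localized polynomial ring over $\Z$. For an ind-regular local ring $(S,\fn)$ we have $\Sym^2_S(\fn)=\fn^2$ and $\gr_\fn S=\Sym(\fn/\fn^2)$, by passage to the colimit.

\begin{lem}\label{lem:delta}
Let $(A,\fm,k)$ be the quotient of a local ring $(S,\fn)$ by an ideal $I$.
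\newline
(a) There is a natural surjection $\delta(A)\to(I\cap\fn^2)/\fn I$, which is bijective if $S$ is ind-regular.
\newline
(b) If $\delta(A)=0$, then $\gr_\fm A=\Sym_k(\fm/\fm^2)$.
\end{lem}

\begin{proof}
The module $\Sym^2_A(\fm)$ is the quotient of $\Sym_S^2(\fn)$ by the image of $I\otimes\fn$. It therefore maps onto $\fn^2/\fn I$, bijectively if $S$ is ind-regular. Since $\fm^2=\fn^2/(I\cap\fn^2)$, this proves (a).

For (b), take $S$ ind-regular. Choose elements of $I$ whose classes form a basis of the image of $I$ in $\fn/\fn^2$, and let $I_0$ be the ideal they generate. Finitely many of these elements form part of a regular system of parameters at any finite stage where they are defined. So $S/I_0$ is ind-regular. By (a), $I=I_0+(I\cap\fn^2)=I_0+\fn I$. Hence $I\subseteq I_0+\fn^j$ for all $j$, and $A$ has the same associated graded ring as $S/I_0$.
\end{proof}

\begin{thm}\label{thm:relation}
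Let $(A,\fm,k)$ be a local ring with a relation of degree $s\ge2$ among $r$ elements whose class in $\delta(A)$ is nonzero. Then $A$ is not $K_n$-regular for $n=2\lfloor r/s\rfloor+3$.
\end{thm}

\begin{proof}
We pass to the universal relation. Let $C=\Z[c_\alpha:|\alpha|=s]$ have weight $0$, let $P=C[X_1,\dots,X_r]$ with each $X_i$ of weight $1$, and put
\[
f=\sum_{|\alpha|=s}c_\alpha X^\alpha,\qquad R=P/(f),\qquad\Kos=\Kos(X;R)=R\Lot_PC.
\]
The given relation defines a homomorphism $R\to A$ sending the $X_i$ into $\fm$, and hence a map of animated $R$-algebras $\Kos\to k$.

The complex $\bbL_{R/P}$ is free on one generator $[f]$, of degree $1$ and weight $s$. In the transitivity triangle
\[
\Omega^1_P\otimes_P\Kos\longrightarrow\bbL_R\otimes_R\Kos\longrightarrow\bbL_{R/P}\otimes_R\Kos,
\]
the boundary of $[f]$ is the class of $df$ in $\Omega^1_P\otimes_PC$. This is zero because $s\ge2$. So $[f]$ lifts to a class $\zeta\in\pi_1(\bbL_R\otimes_R\Kos)$ of weight $s$. The fiber of \eqref{eq:h} is $1$-connected, so $\zeta$ lifts further to a class
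\[
z\in\pi_2\bigl(HH(R)\otimes_R\Kos\bigr)
\]
of weight $s$. Let $u$ be the image of $z$ in $\pi_2(HH(A)\otimes_Ak)$.

Write $A=S/I$ with $(S,\fn)$ ind-regular, and lift $P\to A$ to a map $P\to S$. Let $F\in I\cap\fn^2$ be the image of $f$. By naturality, the maps
\[
\pi_2(HH(A)\otimes_Ak)\longrightarrow\pi_1(\bbL_A\otimes_Ak)\longrightarrow\pi_1(\bbL_{A/S}\otimes_Ak)=I/\fn I
\]
send $u$ to the class of $F$. By Lemma \ref{lem:delta}(a), this is the class of the relation in $\delta(A)$, so it is nonzero.

Let $m=\lfloor r/s\rfloor+1$. Lemma \ref{lem:detect}(b) gives a map $\rho:HH(A)\to N$ with $\rho(\gamma_m(u))\ne0$, and the homotopy of $N$ lies in degrees at most $2m=n-1$. The composite
\[
HH(R)\otimes_R\Kos\longrightarrow N\otimes_R\Kos\longrightarrow N
\]
is a map of animated rings, so it sends $\gamma_m(z)$ to $\rho(\gamma_m(u))$. But $\gamma_m(z)$ has weight $ms>r$. If $A$ were $K_n$-regular, this would contradict Proposition \ref{prop:cone}.
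\end{proof}

This proves Theorem \ref{thm:relation-intro}. Every element of $\delta(A)$ is the class of a relation of degree $2$ among finitely many elements. Using Lemma \ref{lem:delta}(b), we obtain part (a) of Theorem \ref{thm:main-intro}:

\begin{cor}\label{cor:andre}
If $(A,\fm,k)$ is a $K$-regular local ring, then $\delta(A)=0$ and $\gr_\fm A=\Sym_k(\fm/\fm^2)$.
\end{cor}

\begin{cor}\label{cor:smooth}
Let $\Lambda$ be a ring such that, for every prime $\fq$, the field $\kappa(\fq)$ is perfect and $\fq\Lambda_\fq=\fq^2\Lambda_\fq$. For example, $\Lambda$ may be a perfect $\mathbb F_p$-algebra or an absolutely integrally closed ring. Then every $K$-regular $\Lambda$-algebra of finite presentation is smooth over $\Lambda$.
\end{cor}

\begin{proof}
Let $A$ be the local ring of the algebra at a prime lying over $\fq$. Write $A=S/I$, where $(S,\fn)$ is a local ring of $\Lambda[X_1,\dots,X_m]$ and $I$ is finitely generated. By Corollary \ref{cor:andre} and Lemma \ref{lem:delta}(a), the map $I/\fn I\to\fn/\fn^2$ is injective.

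Since $\fq S\subseteq\fn^2$, the space $\fn/\fn^2$ is the cotangent space of the fiber $S/\fq S$. It injects into $\Omega^1_{S/\Lambda}\otimes_Sk$ because $\kappa(\fq)$ is perfect. By Nakayama's lemma, $I$ is generated by elements with linearly independent differentials. Now apply the Jacobian criterion.
\end{proof}

\begin{ex}
Let $A=S/I$, where $(S,\fn)$ is a regular noetherian local ring and $I\subseteq\fn^2$. Then $\delta(A)=I/\fn I$. Suppose that some minimal generator of $I$ has the form $a_1b_1+\dots+a_tb_t$ with $a_i,b_i\in\fn$. This is a relation of degree $2$ among $2t$ elements, so $A$ is not $K_{2t+3}$-regular. The case $t=2$ covers binomial equations and $2\times2$ minors, and $t=3$ covers three-term Pl\"ucker relations.
\end{ex}

\section{Vorst's conjecture for coherent rings}\label{sec:main}

In this section we prove parts (b) and (c) of Theorem \ref{thm:main-intro}. Until Theorem \ref{thm:main}, $(A,\fm,k)$ will be a local ring of valuative dimension at most $d$, with $k$ infinite.

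\begin{lem}\label{lem:reduction}
Let $J\subseteq\fm$ be a finitely generated ideal. Then the graded $k$-algebra $\bigoplus_wJ^w/\fm J^w$ has dimension at most $d$. There are $y_1,\dots,y_d\in J$ such that $J^{w+1}=(y_1,\dots,y_d)J^w$ for some $w$.
\end{lem}

\begin{proof}
Let $B=A[J/x]\subseteq A[1/x]$, with $x\in J$, be a chart of the blow-up of $J$. Let $\fq_0\subset\dots\subset\fq_c$ be a chain of primes of $B$ containing $\fm$, and let $\fq\subseteq\fq_0$ be a minimal prime. The element $x$ is a nonzerodivisor of $B$ lying in $\fq_0$. So $x\notin\fq$ and $\fq\ne\fq_0$. Since $B[1/x]=A[1/x]$, the fraction field of $B/\fq$ is $\kappa(\fp)$, where $\fp$ is the contraction of $\fq$ to $A$.

The domain $B/\fq$ has a chain of primes of length $c+1$, so it lies in a valuation ring of $\kappa(\fp)$ of rank at least $c+1$. Hence $c\le d-1$. Thus the closed fiber of the blow-up has dimension at most $d-1$, which proves the first assertion. The second follows by Noether normalization and Nakayama's lemma.
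\end{proof}

Fix generators of $J$ which include the $y_i$. Let $A_1\subseteq A$ be a finitely generated subring containing them, and let $J_1$ be the ideal they generate in $A_1$. If $A_1$ is large enough, then $J_1^{w+1}=(y_1,\dots,y_d)J_1^w$. The Rees algebra $\bigoplus_wJ_1^w$, with the elements $y_i$ in weight $1$, then satisfies the hypotheses of Proposition \ref{prop:cone}. It maps to $A$ by summation. We call it a \emph{model} of $J$.

\begin{lem}\label{lem:edim}
If $A$ is $K_{d+2}$-regular, then $\dim_k\fm/\fm^2\le d+1$.
\end{lem}

\begin{proof}
The kernel of $\fm/\fm^2\to\Omega^1_A\otimes_Ak$ is a quotient of $\pi_1\bbL_k$, which has dimension at most $1$. So if the lemma fails, there are $x_0,\dots,x_d\in\fm$ whose differentials are independent in $\Omega^1_A\otimes_Ak$.

Let $R$ be a model of $(x_0,\dots,x_d)$ with the $x_i$ in $R_1$. The class $dx_0\cdots dx_d$ in $\pi_{d+1}HH(R)$ has weight $d+1$. By Lemma \ref{lem:detect}(a), it has nonzero image under some $\rho:HH(A)\to N$, where $N$ is a $k$-algebra with homotopy in degrees at most $d+1$. The map $HH(R)\to N$ factors through $N\otimes_R\Kos(y;R)$, so this contradicts Proposition \ref{prop:cone}.
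\end{proof}

The next lemma is a uniform Artin--Rees property. It replaces the finite generation of $\fm$.

\begin{lem}\label{lem:AR}
Suppose that $A$ is $K_1$-regular, and put $c=2d+2$.
\newline
(a) For every finitely generated ideal $J\subseteq\fm$, there are $y_1,\dots,y_d\in J$ with $J^c\subseteq(y_1,\dots,y_d)$.
\newline
(b) For every ideal $\fa\subseteq\fm$ and every $A$-module $M$, the map
\[
\Tor_i^A(\fa^c,M)\longrightarrow\Tor_i^A(\fa,M)
\]
is zero if $i\ge d$. If $M=k$, it is zero for all $i$.
\end{lem}

\begin{proof}
Let $\bigoplus_wJ_1^w$ be a model of $J$. Apply Proposition \ref{prop:cone} with $n=1$ to the graded ring $\bigoplus_wJ_1^{2w}$, the elements $y^2=(y_1^2,\dots,y_d^2)$, and the augmentation $\rho:HH(A)\to A$. The part of this ring in weight $d+1$ is $J_1^c$. We conclude that the composite
\[
J_1^c\longrightarrow A\longrightarrow\Kos(y^2;A)
\]
is null in the derived category of $A_1$. Taking $\pi_0$ gives (a).

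Let $Q(y)$ be the fiber of $A\to\Kos(y;A)$. It is a complex of free $A$-modules in degrees $0,\dots,d-1$, and its map to $A$ factors through the ideal $(y_1,\dots,y_d)$. The natural map $Q(y^2)\to Q(y)$ has entries in $\fm$. If $J\subseteq\fa$, the null-homotopy above gives a factorization
\begin{equation}\label{eq:factor}
J_1^c\longrightarrow Q(y^2)\longrightarrow Q(y)\longrightarrow\fa.
\end{equation}
The composite is the inclusion, since it is so after composing with $\fa\subseteq A$.

Now $\Tor$ commutes with filtered colimits of rings and modules. So every class in $\Tor^A_i(\fa^c,M)$ comes from $\Tor_i^{A_1}(J_1^c,M)$, for a model of some finitely generated ideal $J\subseteq\fa$. By \eqref{eq:factor}, its image in $\Tor_i^A(\fa,M)$ factors through the map
\[
\pi_i\bigl(Q(y^2)\otimes_AM\bigr)\longrightarrow\pi_i\bigl(Q(y)\otimes_AM\bigr).
\]
This map is zero if $i\ge d$ or if $M=k$.
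\end{proof}

\begin{prop}\label{prop:andre}
If $A$ is $K_{2d+3}$-regular, then $\delta(A)=0$ and $\dim_k\fm/\fm^2\le d$.
\end{prop}

\begin{proof}
Let $x_1,\dots,x_e\in\fm$ lift a basis of $\fm/\fm^2$. By Lemma \ref{lem:edim}, $e\le d+1$. From $\fm=(x)+\fm^2$ we get $\fm=(x)+\fm^j$ for all $j\ge1$.

Let $\sum a_i\cdot b_i$ be an element of $\delta(A)$. There is a finitely generated ideal $J\subseteq\fm$ such that all the $a_i$ and $b_i$ lie in $(x)+J^{2d+2}$. By Lemma \ref{lem:AR}(a), they lie in an ideal $(x_1,\dots,x_e,y_1,\dots,y_d)\subseteq\fm$. Our element is therefore the class of a relation of degree $2$ among $r=e+d\le2d+1$ elements. Since $2\lfloor r/2\rfloor+3\le2d+3$, it vanishes by Theorem \ref{thm:relation}.

By Lemma \ref{lem:delta}(b), $\gr_\fm A$ is a polynomial ring in $e$ variables. It is a quotient of $\bigoplus_w(x)^w/\fm(x)^w$, so $e\le d$ by Lemma \ref{lem:reduction}.
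\end{proof}

\begin{prop}\label{prop:flat}
If $A$ is $K_{2d+3}$-regular, then $k$ has flat dimension at most $2d$ over $A$, and $\Tor_*^A(k,k)=\Lambda^*(\fm/\fm^2)$.
\end{prop}

\begin{proof}
Keep the elements $x_1,\dots,x_e$, and let $G=\Kos(x;A)$. Following Serre, we filter $G$ by the subcomplexes $G^{(j)}$ with terms $\fm^{j-i}G_i$, where $\fm^l=A$ for $l\le0$. By Proposition \ref{prop:andre} and Lemma \ref{lem:delta}(b), $\gr_\fm A$ is the polynomial ring on the $x_i$. So $G^{(j)}/G^{(j+1)}$ is the part of weight $j$ in the Koszul complex of this polynomial ring. Hence $G/G^{(1)}=k$, and the inclusions $G^{(j+1)}\subseteq G^{(j)}$ are quasi-isomorphisms for $j\ge1$.

Let $M$ be an $A$-module and let $q$ be an integer. Assume either that $q\ge d+e$, or that $M=k$. We claim that $\pi_q(G^{(1)}\Lot_AM)=0$.

Take $j>e$ and $c=2d+2$. The brutal filtration of $G^{(j)}$ has $e+1$ steps, whose quotients are sums of copies of $\fm^{j-i}[i]$ for $0\le i\le e$. Since $\fm^{cj-i}\subseteq(\fm^{j-i})^c$, Lemma \ref{lem:AR}(b) shows that $G^{(cj)}\to G^{(j)}$ induces zero on $\pi_q(-\Lot_AM)$ of each of these quotients. A composite of $e+1$ such inclusions therefore induces zero on $\pi_q(-\Lot_AM)$. It is also a quasi-isomorphism, and the claim follows.

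Now use the triangle $G^{(1)}\to G\to k$. Since $G$ is a free complex of length $e$, the claim gives $\Tor_q^A(k,M)=0$ for $q>d+e$, and $d+e\le2d$. For $M=k$, it shows that $G\otimes_Ak\to k\Lot_Ak$ is an equivalence, and $\pi_*(G\otimes_Ak)=\Lambda^*(\fm/\fm^2)$.
\end{proof}

\begin{thm}\label{thm:main}
Let $R$ be a $K_{2d+3}$-regular ring of valuative dimension at most $d$. Then the conclusions of Theorem \ref{thm:main-intro}(b) hold at every prime of $R$. If $R$ is coherent, it has weak dimension at most $2d$.
\end{thm}

\begin{proof}
Let $(A,\fm,k)$ be a local ring of $R$, and let $A'$ be its strict henselization. Then $A'$ is $K_{2d+3}$-regular and has infinite residue field. All residue field extensions of $A\to A'$ are algebraic, and the rank of a valuation is unchanged in an algebraic extension. So $A'$ has valuative dimension at most $d$, and Propositions \ref{prop:andre} and \ref{prop:flat} apply to it.

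The map $A\to A'$ is faithfully flat, and $\fm A'$ is the maximal ideal of $A'$. The formation of $\delta$, of $\gr_\fm$ and of $\Tor(k,-)$ commutes with this base change. Hence the conclusions descend to $A$.

If $R$ is coherent, so is $A$. A finitely presented $A$-module $M$ then has a minimal resolution by finite free modules, whose $q$th term has rank $\dim_k\Tor^A_q(k,M)$. This is zero for $q>2d$. Every module is a filtered colimit of finitely presented ones, so $A$ has weak dimension at most $2d$. As this holds at every prime, it holds for $R$.
\end{proof}

\section{A $K$-regular local ring which is not a domain}\label{sec:example}

A regular coherent local ring is a domain; see \cite{Gl}. In this section we show that the rings in Theorem \ref{thm:main-intro}(b) need not be, and that Andr\'e's condition does not imply $K$-regularity.

Let $k$ be a field, put $t_j=t^{1/2^j}$, and let $V=\bigcup_jk[t_j]_{(t_j)}$. This is a valuation ring of rank one. Its maximal ideal $\fn$ is flat and satisfies $\fn=\fn^2$.

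\begin{prop}
The local ring $A=V\times_kV$ has valuative dimension one and is $K$-regular, but it is not a domain.
\end{prop}

\begin{proof}
The quotients of $A$ by its primes are $V$, $V$ and $k$, and $(t,0)(0,t)=0$. So only $K$-regularity needs proof.

The ideal $I=0\times\fn$ is the colimit of the sequence $A\to A\to\cdots$ whose $j$th map is multiplication by $(0,t_j)$. Thus $I$ is flat and idempotent, and $A/I\Lot_AA/I\simeq A/I$. The same holds after adjoining polynomial variables. By Tamme's form of Suslin's excision theorem \cite{Ta}, $K$-theory takes the Milnor square defining $A$, and all its polynomial extensions, to cartesian squares. Since $V$ and $k$ are $K$-regular, so is $A$.
\end{proof}

\begin{ex}
Let $A=V/t\fn$, with maximal ideal $\fm=\fn/t\fn$. From $\fn\otimes_V\fn=\fn$ we get $\fm\otimes_A\fm=\fm=\fm^2$, so $\delta(A)=0$. But $t$ is a nonzero nilpotent in $A$, so $A$ is not $K_1$-regular. Thus the converse of Theorem \ref{thm:main-intro}(a) is false.
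\end{ex}

\end{document}
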